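\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ci}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\mf}{\mathfrak}
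\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ima}{Im}

\title{Rigid flat $G$-bundles are integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an irreducible rigid flat $G$-bundle on a smooth quasi-projective complex variety, with finite abelianization and arbitrary singularities at infinity, has integral monodromy and Stokes data if and only if the eigenvalues of its formal monodromies are algebraic units. This removes the hypotheses of cohomological rigidity, quasi-unipotence and regularity from a theorem of Klevdal and Patrikis. We also show that $\ol{\ZZ}$-points are dense in cohomology jump loci. The proof uses harmonic maps to buildings to deform a $p$-adic local system until it is nearly bounded.
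\end{abstract}

\maketitle

\section{Introduction}

Simpson's conjecture \cite[p.~9]{simpson} predicts that rigid local systems on a smooth projective complex variety are of geometric origin. One consequence can be tested without producing any geometry: the monodromy should be defined over a ring of algebraic integers. Esnault and Groechenig \cite{EG} proved this for $\GL_n$ on quasi-projective varieties, and Klevdal and Patrikis \cite[Theorem 1.2]{KP} for all connected reductive groups, under three restrictions. The local system must be cohomologically rigid, that is, a \emph{reduced} isolated point of its moduli space; this is strictly stronger than rigidity \cite{dJEG}. Its local monodromy must be quasi-unipotent. Finally, the theorems concern local systems, or equivalently connections with regular singularities.

Less is known beyond these restrictions. Rigid local systems of rank two were treated by Simpson and by Corlette--Simpson \cite{CS}, using harmonic maps to trees. De Jong and Esnault \cite{dJE} produce $\ol{\ZZ}_\ell$-points on non-empty moduli spaces of irreducible local systems, without control of the component on which they lie. For $\GL_n$ on open subsets of $\mathbb{P}^1$, Sabbah \cite[Property C]{sabbah:rigid} deduced from the Arinkin--Deligne--Katz algorithm that quasi-unipotent rigid irreducible connections have integral Stokes data.

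In this paper we remove all three restrictions. Let $X$ be a connected smooth quasi-projective complex variety, with good compactification $\ol{X}$ and boundary $D=\bigcup D_i$. Let $G$ be a split connected reductive group over $\ZZ$, and fix a closed embedding $G\subset\SL_r$. A \emph{flat $G$-bundle} $\mc{E}$ is an algebraic $G$-bundle on $X$ with an integrable connection, subject to no condition at infinity. Along an arc going to infinity it has a formal monodromy and an exponential torus. On small sectors it has \emph{splittings}, which are homomorphisms from that torus to $G$ grading the horizontal sections by their exponential growth (see \S\ref{notation}). The \emph{formal eigenvalues} of $\mc{E}$ are the eigenvalues in $\CC^r$ of its formal monodromies along general arcs transversal to the $D_i$.

\begin{defn}\label{defs}
Let $\mc{E}$ be a flat $G$-bundle on $X$, with differential Galois group $H\subset G_\CC$. A \emph{deformation} of $\mc{E}$ is a compatible system of lifts to the rings $\CC[\ve]/\ve^n$. It is \emph{admissible} if its abelianization is constant and each lift is a trivial deformation on the formal completions of general arcs transversal to the $D_i$. We call $\mc{E}$
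\begin{itemize}
\item \emph{$G$-irreducible} if $H$ lies in no proper parabolic subgroup;
\item \emph{$G$-rigid} if every admissible deformation is trivial;
\item \emph{integral} if there are a number field $F$, a dense open $U\subset X$ and a trivialization at the base point, such that the monodromy lies in $G(\cO_F)$ and every arc in $U$ is covered by sectors carrying splittings defined over $\cO_F$.
\end{itemize}
\end{defn}

If $\mc{E}$ is integral, then the Stokes matrices comparing these splittings, and the formal monodromies, also lie in $G(\cO_F)$. Our main theorem is the following.

\begin{thm}\label{mainthm}
Let $\mc{E}$ be a $G$-irreducible and $G$-rigid flat $G$-bundle on $X$ whose differential Galois group $H$ has finite image in the maximal abelian quotient of $G$. Let $\Lambda\subset\CC$ be the ring generated by the formal eigenvalues and their inverses.
\begin{enumerate}
\item The eigenvalues of every monodromy transformation of $\mc{E}$ are integral over $\Lambda$.
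\item The bundle $\mc{E}$ is integral if and only if its formal eigenvalues are algebraic units.
\item If the formal eigenvalues are roots of unity, then $H^0$ is generated by its derived group and the $H$-conjugates of the exponential tori.
\end{enumerate}
\end{thm}

\begin{rmk}
Suppose that $\mc{E}$ has regular singularities and monodromy $\rho$. Then $H$ is the Zariski closure of the image of $\rho$, the formal monodromies are the local monodromies, and the exponential tori are trivial. Admissible deformations are the formal arcs through $\rho$ in the moduli stack of \cite[\S4]{KP}, so rigidity means that $\rho$ is an isolated point, reduced or not. Thus Theorem \ref{mainthm} contains both conclusions of \cite[Theorem 1.2]{KP}, and it proves Simpson's integrality conjecture for $G$.
\end{rmk}

For local systems the method also applies when the deformations are constrained only by cohomological conditions, and to components of positive dimension.

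\begin{thm}\label{jumpthm}
Fix conjugacy classes $\mc{K}_i\subset G(\CC)$ whose eigenvalues are algebraic units. In the character variety $\Hom(\pi_1(X),G)/\!/G$, let $Z$ be the set of completely reducible $\rho$ with local monodromy in $\mc{K}_i$ around $D_i$ that satisfy finitely many given conditions
\[
\dim H^j(X',f^*(\xi\circ\rho))=n,
\]
where $f\colon X'\to X$ is a morphism from a smooth quasi-projective variety and $\xi$ is a representation of $G$. Then the representations conjugate into $G(\ol{\ZZ})$ are Zariski dense in $Z$. In particular, every isolated point of $Z$ is integral.
\end{thm}

\begin{rmk}
Coccia and Litt \cite[Conjecture 1.1.1]{CL} conjecture that the points over a single ring of integers are dense in relative character varieties. They prove this for $\SL_2$ and $\mathrm{PGL}_2$; see \cite{OAI} for $\SL_r$ on curves. We do not prove their conjecture, since the number field in Theorem \ref{jumpthm} varies with the point. Nor do we prove that rigid objects are of geometric origin.
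\end{rmk}

\subsection{Overview of the proof}

The proofs in \cite{EG} and \cite{KP} count $\ell$-adic companions. We use no companions. Given a semisimple local system $V$ over a $p$-adic field, with bounded local monodromy, we construct an algebraic family through $V$ that contains nearly bounded members. If $V$ is rigid, the family is constant, so $V$ is bounded.

A pluriharmonic map to a building gives $V$ a norm whose logarithmic derivatives are the real parts of the branches of a multivalued holomorphic $1$-form $\lambda$. We choose a real linear form $m$ on $\CC$, nearly but not exactly proportional to $\re$. After a small perturbation, $m(\lambda)$ has rational periods and integrates to a multivalued function $\mu$ with values in a circle. The central claim is that $V$ carries a grading by the values of $\mu$. Twisting this grading by rank one local systems on the circle gives the family, and a suitable twist nearly cancels $\re\lambda$.

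Section \ref{criteria} collects algebraic preliminaries. In \S\ref{local} we construct the grading locally over the residue field. In \S\ref{bending} we glue the local gradings modulo a small power of $p$ and lift them to characteristic zero. The obstructions to lifting vanish for the following reason: if $g$ is holomorphic, then $\re g$ has no critical points on the level sets of $m(g)$ other than the critical points of $g$. The same vanishing keeps cohomology constant in the family. This already gives Theorem \ref{jumpthm}. In \S\ref{reduction} we realize a rigid flat $G$-bundle inside the Fourier transform of a regular holonomic module on $X\times\A^1$. The $G$-structure then becomes a cohomology jump condition on an ordinary local system. The main theorems are deduced in \S\ref{deduction}.

The use of harmonic maps to buildings goes back to Gromov--Schoen \cite{GS} and Simpson. Our family generalizes bending along a multicurve. The grading is modelled on the spectral networks of \cite{GMN}, whose relation to buildings is studied in \cite{KNPS}. The vanishing lemma is a form of the microlocal Morse lemma \cite{KS} for sheaves over a Novikov ring, as in Tamarkin's work, and it parallels the absence of holomorphic discs in \cite{SV}. Rescaling of exponents comes from \cite{mochizuki}, and the Galois argument in Lemma \ref{units} is in the spirit of \cite{EK}.

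\section{Notation}\label{notation}

Fundamental groups are topological. Reductive groups other than $G$ may be disconnected. A $p$-adic field is a finite extension of $\QQ_p$. For a good compactification $Y\subset\ol{Y}$, we write $Y^{\log}$ for the real oriented blow-up of $\ol{Y}$ along the boundary components. It is compact, and local systems on $Y$ extend uniquely to it.

We recall the facts about irregular connections that we use; see \cite{malgrange,sabbah:stokes,mochizuki}. An \emph{arc} in $X$ is a small punctured disc around a point at infinity of a smooth algebraic curve mapping to $X$. We write $\mc{O}e^{\mf{a}}$ for the rank one connection with horizontal section $e^{\mf{a}}$. After ramification, the formal completion of a connection along an arc is a sum $\bigoplus\mc{O}e^{\mf{a}}\otimes M_{\mf{a}}$, with the $M_{\mf{a}}$ regular. The polar parts $\mf{a}$ are the \emph{exponents}, and they generate the character group of the \emph{exponential torus}.

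A \emph{splitting} on a sector is a grading of the horizontal sections by the exponents, such that a homogeneous fundamental matrix has the form $\Psi\cdot\mathrm{diag}(e^{\mf{a}})$ with $\Psi^{\pm1}$ of moderate growth. For a flat $G$-bundle we require the resulting action of the exponential torus to factor through $G$. The graded pieces of the splittings glue to a local system $\bigoplus\gr_{\mf{a}}$. It determines the formal completion, and its monodromy is the \emph{formal monodromy}.

Along a dense Zariski open subset of each $D_i$, splittings exist on sectors in all variables (Sibuya's theorem). Hence these data are locally constant as a transversal arc moves. A horizontal analytic section is algebraic if it has moderate growth on the transversal arcs through a non-empty open subset of each $D_i$. A local subsystem that is compatible with splittings covering every arc in a dense Zariski open set is algebraic on every curve in that set, and so comes from an algebraic subconnection.

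\section{Integrality and deformation criteria}\label{criteria}

\begin{lem}\label{valuative}
Let $\Lambda$ be a finitely generated subring of a finitely generated field $k$ of characteristic zero. An element $x\in k$ is integral over $\Lambda$ if $|x|\le1$ for every embedding of $k$ in a $p$-adic field under which $|\Lambda|\le1$.
\end{lem}
\begin{proof}
If $x$ is not integral, then $1/x$ lies in a maximal ideal of $\Lambda[1/x]$, with finite residue field. By flatness over $\ZZ$, the $\ol{\ZZ}_p$-points reducing to this ideal form a non-empty $p$-adically open set. It therefore contains a generic point. The corresponding embedding extends to $k$ and has $|x|>1$.
\end{proof}

\begin{prop}\label{Gintegral}
Let $\Gamma\subset G(\CC)$ be a finitely generated group that acts semisimply on $\CC^r$ with algebraic integer eigenvalues. Then $\Gamma$ is conjugate into $G(\cO_F)$ for a number field $F$.
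\end{prop}
\begin{proof}
The representation $\CC^r$ is defined over a number field, and hence so is the reductive Zariski closure of $\Gamma$. Its embedding in $G$ is conjugate to one defined over $\ol{\QQ}$ \cite[Proposition 2.3.3]{drinfeld}. So we may assume that $\Gamma\subset G(\ol{\QQ})$. The trace form is non-degenerate on the span of $\Gamma$, so $\Gamma$ is bounded at every finite place. It is therefore conjugate into $G(\ol{\ZZ}_p)$ at every such place \cite[Theorem 4.8]{BHKT}. The local-to-global statement \cite[Proposition 3.1]{KP} finishes the proof.
\end{proof}

The next lemma holds equally for flat bundles and for local systems. Part (2) also holds on a formal punctured disc.

\begin{lem}\label{structuregroup}
Let $H\subset\GL_n$ be reductive, let $\mc{P}$ be a flat $H$-bundle, and let $M$ be the associated connection.
\begin{enumerate}
\item Suppose that $\det H$ is finite. For $N$ large, a deformation of $M$ to which all horizontal linear forms on $M^{\otimes k}$, $k\le N$, lift comes from a deformation of $\mc{P}$.
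\item A deformation of $\mc{P}$ is trivial if the induced deformation of $M$ is trivial. In particular, a direct summand of a trivial deformation is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $\det H$ is finite, $H$ is the stabilizer of a tuple $v$ of linear forms on tensor powers of degree at most some $N$. Reductions to $H$ are horizontal sections with values in the orbit of $v$. The obstruction to lifting a reduction by one order lies in $H^1(\mf{gl}_n/\fh)$. The tangent space $\mf{gl}_n/\fh$ to the orbit is a direct summand of the space of tuples, where the obstruction vanishes by hypothesis.

(2) Trivialize the deformation modulo $\ve^n$, and let $\xi\in H^1(\fh)$ be its class at the next order. Automorphisms of a trivial deformation lift, so the image of $\xi$ in $H^1(\mf{gl}_n)$ is zero. As $\fh$ is a direct summand, $\xi=0$. For the last assertion take $H$ to be a Levi subgroup.
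\end{proof}

\section{Local gradings}\label{local}

\subsection{Norms and gradings}

A \emph{norm} on a local system $V$ over a non-archimedean field is a family of norms on the stalks, each having an orthogonal basis, that is continuous for the distance $\sup_v|\log\|v\|-\log\|v\|'|$. It is \emph{split} at $x$ if some basis of local sections is orthogonal at all points near $x$.

Let $A$ be $\RR$ or a circle. An \emph{$A$-grading} of a sheaf $V$ on a space $B$ is a sheaf $\wt{V}$ on $B\times A$, with support proper and finite over $B$, whose direct image is $V$. We write $V_\alpha$ for its restriction to $B\times\{\alpha\}$. For a local system, a grading amounts to decompositions $V_x=\bigoplus_\alpha V_{x,\alpha}$ such that, for $x'$ near $x$, the space $V_{x,\alpha}$ is the sum of the $V_{x',\alpha'}$ with $\alpha'$ near $\alpha$. Gradings pass to duals, tensor products and pullbacks.

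In this section the coefficient field is a finite field $\FF$ with the trivial absolute value. The balls of a norm then form a flag, and the flag at any point near $x$ refines the flag at $x$.

\begin{lem}\label{segment}
Let $V$ be normed on $[a,b]$ and split at every point, by bases with $\log\|e_j\|=\nu_j$ for fixed continuous functions $\nu_j$. Suppose that the indices are divided into totally ordered classes. Suppose also that for $i$ in an earlier class than $j$, the function $\nu_i-\nu_j$ is negative at $a$, positive at $b$, and has one zero. Then the flags defined by the classes at $a$ and at $b$ are opposite. Near each point, the resulting decomposition $V=\bigoplus V_I$ is given by grouping a splitting basis into classes.
\end{lem}
\begin{proof}
It suffices to treat two classes $I<J$. Let $W$ be the ball at $a$ spanned by the $e_i$ with $i\in I$. We claim that near every point $W$ is spanned by the $I$-part of a splitting basis. Suppose this holds just before $\theta_0$, and take any splitting basis $(e_j)$ near $\theta_0$. Compare the two bases at a point $\theta<\theta_0$ where no $\nu_i-\nu_j$ vanishes. We find that $W$ is spanned by vectors $e_i+\sum_{j\in J}c_{ji}e_j$, with $c_{ji}\neq0$ only if $\nu_j(\theta)<\nu_i(\theta)$. These inequalities persist after $\theta$, which proves the claim.

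Symmetrically, the ball $W'$ at $b$ belonging to $J$ is spanned by the $e_j$ plus terms of strictly smaller norm near $\theta_0$. The two spanning sets together form a splitting basis.
\end{proof}

We will use the lemma in families. Suppose that $V$ is normed on a manifold and split off a closed set of Hausdorff codimension at least two. Suppose that a region is foliated by segments along which the $\nu_j$ satisfy the hypotheses. The flags at the ends are locally constant, and almost every segment misses the exceptional set. By continuity we get a unique orthogonal decomposition by classes on the whole region. By the Krull--Schmidt theorem, applied to germs, the summands are split wherever $V$ is.

\subsection{Adapted gradings}

Fix $\phi\in(0,\pi/2)$ and put $m(z)=\ima(e^{-i\phi}z)$.

\begin{defn}
Let $g_1,\dots,g_n$ be the roots of a monic polynomial with holomorphic coefficients on the germ of a complex manifold, and suppose that they all vanish at the centre. A \emph{model with sheets $g_j$} is a normed $\FF$-local system on the complement of a divisor in this germ which, off a closed set of Hausdorff codimension at least two, is split by bases with $\log\|e_j\|=\re g_j$. An $\RR$-grading is \emph{adapted} if every stalk has an orthogonal basis with $\log\|e_j\|=\re g_j$ and with $e_j$ homogeneous of degree $m(g_j)$.
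\end{defn}

\begin{prop}\label{adapted}
Every model has a unique adapted grading near the centre.
\end{prop}

This is an analogue of the normal form for Stokes data, with vanishing functions in place of poles. As in that theory, the proof is an induction on levels.

\begin{proof}
We may enlarge the divisor. Indeed, degrees that are distinct at a point of the divisor stay apart nearby, so an adapted grading extends by continuity wherever the norm does. By uniqueness and Galois descent, we may pass to a normal cover on which the $g_j$ are single-valued. We may then pass to a resolution, since the gradings at the points of the compact central fibre glue by uniqueness.

So assume that the divisor is $z_1\cdots z_l=0$ and that each non-zero $g_i-g_j$ is a unit times a non-constant monomial in $z_1,\dots,z_l$. An \emph{orbit} will mean an orbit of the simultaneous rotation of these coordinates. Near the centre, the argument of each non-zero $g_i-g_j$ increases strictly along orbits. We use induction on the number of distinct sheets, the case of one sheet being clear. The monomials of the $g_j-g_1$ are totally ordered by divisibility, because their differences are again monomials times units. If $w$ is the least of them, then
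\[
g_j-g_1=w\,(c_j+o(1)).
\]
Divide the indices into classes $I$ according to the value $c_I$ of $c_j$. There are at least two classes.

Put $\vartheta=\arg w$. For a direction $\vartheta_0$, write $J\prec I$ if $(c_I-c_J)e^{i(\vartheta_0-\phi)}$ is real and positive. Call $\vartheta_0$ \emph{singular} if this occurs for some pair. In that direction the classes $I$ and $J$ have the same degree to leading order, and $J$ has the smaller norm. Fix a small angle $\kappa$, shrink the germ so that the error terms are negligible compared with $\kappa$, and call $|\vartheta-\vartheta_0|\le2\kappa$ a \emph{thin sector}.

\emph{Existence.} For $\vartheta$ at distance at least $\kappa$ from the singular directions, apply Lemma \ref{segment} to the orbit segments over
\[
[\vartheta-\phi-\pi/2,\ \vartheta-\phi+\pi/2].
\]
Each pair of classes crosses exactly once on such a segment. We obtain an orthogonal decomposition $A(\vartheta)$ by classes, which does not change as $\vartheta$ moves between consecutive singular directions.

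Let $A^-$ and $A^+$ be the decompositions before and after a singular direction $\vartheta_0$. Both are orthogonal for $|\vartheta-\vartheta_0+\phi|\le\pi/2-\kappa$. On this whole range, class $J$ has smaller norm than class $I$ only if $J\prec I$. Hence $A^+=uA^-$ with
\[
u\in1+\mf{n},\qquad\mf{n}=\bigoplus_{J\prec I}\Hom(A^-_I,A^-_J).
\]
On the thin sector all elements of the nilpotent algebra $\mf{n}$ have norm less than $1$. The isometries $u$ therefore glue the summands $A_I$ into a model $\gr_I$, which has a unique adapted grading by induction.

Off the thin sectors, grade $V$ through $A$. On a thin sector, let $\Gamma^\pm$ be the gradings obtained through $A^\pm$, and put
\[
V_\alpha=\Gamma^-_{\le\alpha}\cap\Gamma^+_{\ge\alpha}.
\]
At each point, factor $u=u'u''$ with $u'\in1+\mf{n}_{<0}$ and $u''\in1+\mf{n}_{\ge0}$, the degrees being taken for $\Gamma^-$. Then $V_\alpha=u'\Gamma^-_\alpha$, so the $V_\alpha$ decompose the stalk and have orthogonal bases of the required kind. They vary continuously because both filtrations do. Before $\vartheta_0-\kappa$ we have $\mf{n}=\mf{n}_{>0}$ and $u'=1$. After $\vartheta_0+\kappa$ we have $\mf{n}=\mf{n}_{<0}$ and $u'=u$. So the gradings glue.

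\emph{Uniqueness.} Let $\Gamma$ be an adapted grading. Off the thin sectors, grouping its degrees by classes gives a locally constant orthogonal decomposition $A'$. On a thin sector, the sum of the classes with a given leading degree is constant, and so is the flag of balls that separates these classes. Thus $A'$ changes across the sector by a transformation that is triangular for $\prec$. If $\vartheta_0$ lies between $\vartheta$ and an endpoint $\vartheta-\phi\pm\pi/2$, then $J\prec I$ implies that $J$ has smaller norm than $I$ at that endpoint. So $A'(\vartheta)$ splits the flags at both endpoints, and $A'=A$. The grading $\Gamma$ induces an adapted grading on each subquotient $\gr_I$. By induction, $\Gamma$ is therefore determined off the thin sectors.

Now follow an orbit. If two distinct sheets have the same degree at time $\theta_0$, then $g_i-g_j\in e^{i\phi}\RR$. Its argument is increasing, so just after $\theta_0$ the degrees are in the same order as the norms. Hence the increasing filtration $\Gamma_{\le}$ just after $\theta_0$ is obtained from that at $\theta_0$ by refining each graded piece by its flag of balls. Together with continuity, this shows that $\Gamma_\le$ at one time determines it at all later times. Likewise $\Gamma_\ge$ at one time determines it at all earlier times. So $\Gamma$ is determined everywhere.
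\end{proof}

\section{Bending $p$-adic local systems}\label{bending}

\subsection{Statement}

Let $Y\subset\ol{Y}$ be a good compactification of a connected smooth quasi-projective variety. Let $K$ be a $p$-adic field with residue field $\FF$ and uniformizer $\varpi$, normalized by $|\varpi|=e^{-1}$. Adjoin a multiplicative system of powers $\varpi^a$, $a\in\RR$, and complete. This gives a field $\KK$ with orthogonal $K$-basis $(\varpi^a)_{0\le a<1}$. Let $\cO$ be its valuation ring and $\mf{m}$ the maximal ideal.

Let $\Ci$ be a circle, and let $\mc{K}_y$ be the rank one local system of $\KK[y^{\pm1}]$-modules on $\Ci$ with monodromy $y$. If $\mc{F}$ is an $\Ci$-graded sheaf of $\KK$-vector spaces on $B$, its \emph{bending} is
\[
\mc{F}_y=\pr_{B*}(\wt{\mc{F}}\otimes\mc{K}_y).
\]
It specializes to $\mc{F}$ at $y=1$, and its formation commutes with tensor products and pullbacks. The bending of a local system is a local system of free modules. Since $\mc{K}_y$ is trivial off any point $\alpha\in\Ci$, projecting first to $\Ci$ shows that
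\begin{equation}\label{constancy}
R\Gamma_c(B,\mc{F}_\alpha)=0\quad\Longrightarrow\quad R\Gamma_c(B,\mc{F}_y)\cong R\Gamma_c(B,\mc{F})\otimes\KK[y^{\pm1}].
\end{equation}

A \emph{test datum} consists of a good compactification $j'\colon Y'\to\ol{Y}{}'$, a morphism $f\colon Y'\to Y^k$ that extends to the compactifications, and a locally closed union $E$ of strata of $\ol{Y}{}'$.

\begin{thm}\label{bendthm}
Let $V$ be a semisimple $K$-local system on $Y$ whose local monodromies have eigenvalues of absolute value $1$. Fix $\eta>0$, a finite subset of $\pi_1(Y)$, and finitely many test data. After a finite extension of $K$, there are a circle $\Ci$, a point $\alpha_0\in\Ci$ and an $\Ci$-grading of $V_\KK$ with the following properties.
\begin{enumerate}
\item Every point of $\ol{Y}$ has a neighbourhood on whose intersection with $Y$ the family $V_y$ is constant.
\item For each test datum, $R\Gamma_c\bigl(E,(Rj'_*f^*V_\KK^{\boxtimes k})_{\alpha_0}\bigr)=0$.
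\item For some $y_0\in\KK^\times$, the eigenvalues on $V_{y_0}$ of the chosen elements of $\pi_1(Y)$ have absolute value at most $e^\eta$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{The spectral variety}

The analytic input is the following theorem.

\begin{thm}[\cite{GS,JZ,BDDM,DM}]\label{harmonic}
Let $V$ be as in Theorem \ref{bendthm}. After a finite extension of $K$, there are a locally Lipschitz norm on $V$ and a closed subvariety $\Sigma$ of the logarithmic cotangent bundle of $\ol{Y}$, finite over $\ol{Y}$, with the following properties. Off a closed set of Hausdorff codimension at least two, $V$ is split by bases with $d\log\|e_j\|=\re\lambda_j$, where the $\lambda_j$ are the branches of $\Sigma$, taken with multiplicities. The residues of the $\lambda_j$ along the boundary vanish.
\end{thm}

Here is the translation from the references. They provide an equivariant pluriharmonic map of logarithmic energy growth to the extended building of the Zariski closure of the monodromy. If that group is disconnected, one works on a finite Galois cover and takes the barycentre of the translates of the map. One then embeds the building in the space of norms. The splitting is the regularity theorem of Gromov and Schoen. The variety $\Sigma$ is cut out by the logarithmic symmetric differentials attached to the map. Finally, the local monodromies have translation length zero, so the energy on transversal discs is finite, which forces the residues to vanish.

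Let $\lambda$ be the tautological form on $\Sigma$. For a test datum, put $\Sigma'=\ol{Y}{}'\times_{\ol{Y}^k}\Sigma^k$. Let $\lambda'$ be the map from $\Sigma'$ to the logarithmic cotangent bundle of $\ol{Y}{}'$ that adds the pullbacks of the $k$ covectors. We measure covectors with fixed metrics on the logarithmic cotangent bundles. Since residues vanish, the values of $\lambda$ and $\lambda'$ at a point are covectors on the stratum through that point.

\begin{lem}\label{primitives}
\leavevmode
\begin{enumerate}
\item The norm extends continuously to $Y^{\log}$, and is locally constant on the fibres over $\ol{Y}$.
\item Near each $\sigma\in\Sigma$ there is a unique continuous function $g_\sigma$ with $g_\sigma(\sigma)=0$ and $dg_\sigma=\lambda$ on the smooth locus.
\item Near a zero $\sigma'\in\Sigma'$ of $\lambda'$, the sum $g'$ of the $k$ local primitives satisfies $|g'-g'(\sigma')|\le C|\lambda'|$.
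\end{enumerate}
\end{lem}
\begin{proof}
Locally $\lambda=\sum a_i\,dz_i/z_i+\sum b_i\,dw_i$, where $a_i$ vanishes over $z_i=0$. Hence $|a_i|\le C|z_i|^\kappa$ for some $\kappa>0$. So the derivative of the norm is integrable along radii, and its integral around small boundary circles tends to zero. This gives (1).

On a resolution of $\Sigma$ the form $\lambda$ is logarithmic without residues. It is therefore holomorphic, and hence closed. Its pullback to a disc in the resolution depends only on the composite map to $\Sigma$: it is given by the same formula, omitting the terms with $z_i\equiv0$. So its local primitives are constant on the fibre over $\sigma$, and those vanishing there glue near the fibre. For the same reason, the two pullbacks of this primitive to the fibre product of the resolution with itself over $\Sigma$ differ by a locally constant function. That function is zero near $\sigma$, which gives (2).

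Along a real analytic arc $\gamma(u)$ starting at $\sigma'$, the logarithmic velocity is $O(1/u)$. So $g'-g'(\sigma')$ vanishes to at least the order of $\lambda'$, and (3) follows by curve selection.
\end{proof}

Choose $\phi$ so close to $\pi/2$ that
\begin{equation}\label{phichoice}
\cot\phi\int_\gamma\max_j|\lambda_j|<\eta/2
\end{equation}
for smooth loops $\gamma$ representing the chosen elements of $\pi_1(Y)$.

Cover $\Sigma$ by finitely many small open sets $O_a$, each a connected component of the preimage of a ball, with primitives $g_a$ defined near their closures. Choose a subordinate subanalytic partition of unity $\rho_a$ whose members are locally pulled back from $C^1$ functions on $\ol{Y}$. The differences $m(g_a-g_b)$ take finitely many values. By Lemma \ref{primitives}(3), so do the sums $m(g_{a_1}+\dots+g_{a_k})$ on the zero sets of the maps $\lambda'$; we call these the \emph{critical values}.

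Given a small $\delta>0$, Dirichlet's theorem provides an integer $q\geq1$ such that all these values lie within $\delta/q$ of $q^{-1}\ZZ$. Put $\Ci=\RR/q^{-1}\ZZ$ and $\alpha_0=1/(2q)$. Let $r_{ab}$ be the difference between $m(g_a-g_b)$ and the nearest point of $q^{-1}\ZZ$. The $r_{ab}$ form a cocycle, so the functions
\[
m(g_a)-\sum_b\rho_b\,r_{ab}
\]
glue to a continuous map $\mu\colon\Sigma\to\Ci$. Near each $\sigma$ we can write $\mu=m(g_\sigma)+\beta_\sigma$, where $\beta_\sigma$ is pulled back from $\ol{Y}$ and $|d\beta_\sigma|\le C\delta/q$. The constants here and below do not depend on $\delta$ or $q$. The following two estimates hold.
\begin{itemize}
\item[(T1)] If $\sigma_1\ne\sigma_2$ lie over the same point, then $|d\beta_{\sigma_1}-d\beta_{\sigma_2}|\le C\delta\,|\sigma_1-\sigma_2|$.
\item[(T2)] If $(\sigma_1,\dots,\sigma_k)\in\Sigma'$ and $\sum\mu(\sigma_i)=\alpha_0$, then $\lambda'\neq0$ and $|\sum f^*d\beta_{\sigma_i}|\le C\delta\,|\lambda'|$ at this point.
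\end{itemize}
In (T1) the left side vanishes on a fixed neighbourhood of the diagonal, and $|\sigma_1-\sigma_2|$ is bounded below elsewhere. In (T2), the number $m(\sum g_{a_i})$ is at distance at least $1/(4q)$ from every critical value. Lemma \ref{primitives}(3) and compactness then give $|\lambda'|\ge1/(Cq)$.

\subsection{The grading modulo $\varpi^\epsilon$}

For $x\in\ol{Y}$, let $\ol{V}(x)$ be the reduction modulo $\mf{m}$ of the unit ball of $V_\KK$ for the norm at $x$. It is an $\FF$-local system on a punctured neighbourhood of $x$. For $x'$ near $x$, the chain of balls in $V$ at $x'$ refines that at $x$. So the norm at $x'$ induces a norm on $\ol{V}(x)$, and a basis orthogonal at $x'$ is orthogonal at $x$. Thus $\ol{V}(x)$ is a model, whose sheets are the branches of the $g_\sigma$ for $\sigma$ above $x$. Indeed, the logarithmic norms have the same differentials as the real parts of these sheets, and both tend to zero at $x$.

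Choose a vector tangent to the stratum of $x$ on which the covectors $\re\sigma$ take distinct values. Lemma \ref{segment}, applied to segments in this direction, gives a unique orthogonal decomposition
\[
\ol{V}(x)=\bigoplus_\sigma\ol{V}(\sigma),
\]
in which $\ol{V}(\sigma)$ is a model whose sheets are the branches of $g_\sigma$. Give $\ol{V}(\sigma)$ its adapted grading, shifted by $\beta_\sigma$. This defines an orthogonal $\Ci$-grading of $\ol{V}(x)$ whose degrees are the values of $\mu$.

These gradings are compatible as $x$ moves. For $x_1$ near $x$, the model $\ol{V}(x_1)$ is the associated graded of $\ol{V}(x)$ for the norm at $x_1$. Consider the piece of $\ol{V}(\sigma)$ of a given degree at $x_1$. It induces an orthogonal summand of $\ol{V}(x_1)$ whose sheets come from certain points $\sigma_1$ above $x_1$. By uniqueness this summand is the sum of the corresponding $\ol{V}(\sigma_1)$. The grading induced on it is adapted, up to the common shift. By Proposition \ref{adapted}, it is therefore the grading constructed at $x_1$.

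Let $\cL\subset V_\KK$ be the sheaf on $Y^{\log}$ of sections of norm less than $1$. Its stalks are isomorphic to $\mf{m}^n$. For a normed $\FF$-local system $W$, define $\cL(W)\subset W\otimes\FF[\varpi^\RR]$ in the same way. Near $x$, and for small $\epsilon>0$, there is a canonical identification
\begin{equation}\label{chart}
\cL/\varpi^\epsilon\cong\cL(\ol{V}(x))/\varpi^\epsilon.
\end{equation}
To see this, note that the left side is the sum of the quotients $V^{<e^a}/V^{<e^{a-\epsilon}}$ over $a\in\RR/\ZZ$. Each non-zero quotient is a subquotient of a single step of the chain of balls at $x$.

The identifications \eqref{chart} are transitive under passage from $x$ to $x_1$. So the gradings coming from two charts agree near any common point, once $\epsilon$ is small enough. By compactness, for some $\epsilon>0$ they glue to a grading $\wt{\cL}_1$ of $\cL_1=\cL/\varpi^\epsilon$. The dual gradings likewise give a graded sheaf $\wt{\cL}{}_1^\vee$ attached to $V^\vee$.

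\subsection{Acyclicity}

Let $W$ be a normed and graded $\FF$-local system near a point, with a single degree at that point. Call $W$ \emph{transversal} if a neighbourhood of the point is the product of a parameter space and a rectangle, with coordinates $(u,u')$, such that the following functions are $\frac1{10}$-Lipschitz on each rectangle:
\begin{itemize}
\item $\log\|v\|-u$, for each non-zero section $v$;
\item $\alpha_i-u'$, where $\alpha_1\le\dots\le\alpha_n$ are the degrees, listed with multiplicity.
\end{itemize}

\begin{lem}\label{acyclic}
Let $B$ be the preimage in a real blow-up of a closed union of strata, let $\mc{C}$ be a flat $\Ci$-graded sheaf of $\cO/\varpi^\epsilon$-modules on $B$, and let $\alpha\in\Ci$. Suppose that near each point, for some $\epsilon'>0$, the graded sheaf $\mc{C}/\varpi^{\epsilon'}$ is a finite sum of sheaves $\cL(W)/\varpi^{\epsilon'}$. Here each $W$ is orthogonally graded with a single degree at the point, and is transversal if that degree is $\alpha$. Then $R\Gamma(B,\mc{C}_\alpha)=0$.
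\end{lem}
\begin{proof}
Choose a finite cover by such neighbourhoods, small enough that only transversal summands contribute to $\mc{C}_\alpha$. Choose a smooth partition of unity $\chi_b$ subordinate to it. By flatness and d\'evissage, we may take $\epsilon$ as small as we like.

For a continuous function $\psi$ with values in $[-\epsilon,0]$, let $\mc{C}^\psi\subset\mc{C}_\alpha$ be the subsheaf with stalks $\varpi^{-\psi(x)}\mc{C}_{\alpha,x}$. Locally it is defined by the condition $\log\|v\|<\psi$. The functions $\psi_l=-\epsilon\sum_{b>l}\chi_b$ give a finite filtration of $\mc{C}_\alpha$. Each quotient has compact support in a single chart, and the $\psi_l$ are $\frac1{10}$-Lipschitz on all the rectangles. By proper base change, it suffices to prove acyclicity for one transversal summand $W$ on one rectangle. We take the rectangle narrow enough that all degrees are below $\alpha$ on its lower edge and above $\alpha$ on its upper edge.

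Push $W_\alpha$ forward to the $u$-axis. We claim that the natural map from the constant sheaf $W$ to this direct image is an isomorphism. On a vertical segment each $\alpha_i$ increases strictly and crosses $\alpha$ once, so the dimensions agree. A vector whose degree $\alpha$ components all vanish stays in $W_{<\alpha}$ from the bottom of the segment to the top, where $W_{<\alpha}=0$. This proves the claim.

For $c\in\RR$, the condition $\log\|v\|<c+\psi_l$ on $W_\alpha$ therefore defines a subsheaf $W^{c,l}$ of the constant sheaf $W$ on the $u$-interval. Let $x$ be a point where the degree $\alpha$ occurs, and let $v\in W_{x,\alpha}$. On the vertical segment at a small distance $h$ to the right, $v$ is the sum of its components $v_i$ at points $x_i$ whose heights differ from that of $x$ by at most $h/9$. The Lipschitz bounds give
\[
\max_i\bigl(\log\|v_i\|_{x_i}-\psi_l(x_i)\bigr)\ \ge\ \max_i\log\|v_i\|_x-\psi_l(x)\ \ge\ \log\|v\|_x-\psi_l(x).
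\]
So the stalks of $W^{c,l}$ decrease from left to right. The sheaf is thus an iterated extension of constant sheaves on initial open subintervals, and its cohomology is its stalk at the right endpoint. There $\psi_l=\psi_{l-1}$, so $W^{c,l}/W^{c,l-1}$ is acyclic. The quotient we want is the direct sum of these over $c$.
\end{proof}

The lemma applies in two cases, provided that $\delta$ is small:
\begin{itemize}
\item[(A1)] to $\cL_1^\vee\otimes\cL_1$ on $Y^{\log}$, for every $\alpha\ne0$;
\item[(A2)] to $f^*\cL_1^{\boxtimes k}$ over any closed union of strata of a test datum, for $\alpha=\alpha_0$.
\end{itemize}
The local summands $W$ are $\ol{V}(\sigma_2)^\vee\otimes\ol{V}(\sigma_1)$ in the first case and $f^*(\ol{V}(\sigma_1)\boxtimes\dots\boxtimes\ol{V}(\sigma_k))$ in the second. Let $\xi$ be the covector $\sigma_1-\sigma_2$, respectively $\lambda'$. If the degree of $W$ is $\alpha$, then $\xi\ne0$. Foliate a neighbourhood by complex discs tangent to the strata, in a direction where $|\xi|$ is attained, with a coordinate $w$ such that $\xi(\partial_w)=1$. Put $(u,u')=(\re w,m(w))$.

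Along a path, the rate of change of the logarithmic norm of a vector of $\ol{V}(\sigma)$ lies between the extreme values of $\re\lambda$ on the branches through $\sigma$. This is clear for paths that miss the exceptional set, and follows for all paths by continuity. The degrees similarly move with the values of $m(\lambda)+d\beta_\sigma$. The branches are as close to $\sigma$ as we like on a small neighbourhood, and the contribution of the $d\beta_\sigma$ is $O(\delta)$ by (T1) and (T2). Hence $W$ is transversal.

\subsection{Lifting the grading}

\begin{prop}\label{lift}
The grading of $\cL_1$ lifts to an orthogonal $\Ci$-grading of $V_\KK$ on $Y^{\log}$, with the same degrees.
\end{prop}
\begin{proof}
Put $\cO_1=\cO/\varpi^\epsilon$ and $\mf{m}_1=\mf{m}\otimes\cO_1$. Then $\mf{m}_1$ is flat and $\mf{m}_1\otimes\mf{m}_1=\mf{m}_1$. Consider the complexes $\mc{F}$ of $\cO_1$-modules on $Y^{\log}\times\Ci$ with $\mf{m}_1\otimes\mc{F}=\mc{F}$. They form a monoidal category under convolution along $\Ci$, whose unit is $\mf{m}_1$ placed on $Y^{\log}\times\{0\}$. The evaluation pairing and the identity endomorphism have degree zero and norm one. So they exhibit $\wt{\cL}{}_1^\vee$ as the dual of $\wt{\cL}_1$.

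Let $\mc{Q}$ be the derived direct image to $\Ci$ of the convolution of these two sheaves. Duality identifies the map
\[
R\Hom_{\cO_1}(\wt{\cL}_1,\wt{\cL}_1)\longrightarrow R\Hom_{\cO_1}(\cL_1,\cL_1)
\]
with the result of applying $R\Hom(\mf{m}_1,-)$ to $R\Gamma_{\{0\}}(\Ci,\mc{Q})\to R\Gamma(\Ci,\mc{Q})$. By (A1) and proper base change, $\mc{Q}$ is supported at $0$. So this map is an isomorphism. The same then holds over $\cO$, because $\wt{\cL}_1\otimes^L_\cO\cO_1$ has two cohomology sheaves, both isomorphic to $\wt{\cL}_1$.

Put $\cL_n=\cL/\varpi^{n\epsilon}$, so that $\cL_{n+1}$ is an extension of $\cL_n$ by $\cL_1$. Suppose that $\cL_n$ has a grading $\wt{\cL}_n$ which is an iterated extension of copies of $\wt{\cL}_1$. Then
\[
\Ext^1_\cO(\wt{\cL}_n,\wt{\cL}_1)\cong\Ext^1_\cO(\cL_n,\cL_1),
\]
and so $\cL_{n+1}$ has a compatible grading of the same kind. The stalks of $\cL$ are complete, so in the limit we get an orthogonal decomposition of every stalk of $V_\KK$.

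It remains to check continuity. Take an arc of $\Ci$ and a small connected open set on which no degree is an endpoint of the arc. The projector onto the degrees in the arc is locally constant modulo every power of $\varpi$. It is thus a continuous map to a totally disconnected space, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bendthm}]
Take the grading of Proposition \ref{lift}. Near a point of $\ol{Y}$ the degrees miss some point of $\Ci$. This gives (1).

For (2) we may assume that $E$ is closed. Let $B$ be its preimage in the real blow-up, and put $W=f^*V_\KK^{\boxtimes k}$. The groups in question are the $H^i(B,W_{\alpha_0})$. Let $\mc{C}\subset W_{\alpha_0}$ be the subsheaf of sections of norm less than $1$. By (A2), $\varpi^\epsilon$ acts bijectively on $H^i(B,\mc{C})$, so this group equals $H^i(B,W_{\alpha_0})$. On the other hand, $\mu$ is subanalytic, so $W_{\alpha_0}$ is constructible for a finite triangulation of $B$. Hence $\mc{C}$ lies in a constructible subsheaf of finitely generated $\cO$-modules. The $\KK$-vector space $H^i(B,W_{\alpha_0})$ is then a quotient of a finitely generated $\cO$-module, so it is zero.

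For (3), put $s=1/\sin\phi$. Choose $y_0$ so that $\mc{K}_{y_0}$ has a norm in which local sections have size proportional to $e^{s\alpha}$. This gives $V_{y_0}$ a continuous norm. Perturb the loops in \eqref{phichoice} so that they avoid the exceptional set and the discriminant of $\Sigma$, and so that distinct branches have equal degree at only finitely many of their points. Between these points, $V_{y_0}$ is an orthogonal sum of pieces whose logarithmic norms have differentials
\[
\re\lambda_j+s\,d\mu_j=\cot\phi\,\ima\lambda_j+O(\delta).
\]
For $\delta$ small, \eqref{phichoice} shows that transport around each loop has operator norm at most $e^\eta$.
\end{proof}

\section{Reduction to regular singularities}\label{reduction}

In this section $\mc{E}$ and $H$ are as in Theorem \ref{mainthm}. Let $\mc{P}$ be the reduction of $\mc{E}$ to $H$, let $M$ be the associated connection of rank $r$, and put $d=\dim X$. Irreducibility implies that $H$ is reductive and has no invariants in $\mf{g}^{\mathrm{der}}$. The hypothesis on the abelianization gives $\fh\subset\mf{g}^{\mathrm{der}}$. Hence $\fh^H=0$.

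\subsection{Rescaling and the Fourier transform}

By \cite{DK,ito}, the enhanced solution functor identifies the derived category of holonomic $\mc{D}$-modules on a smooth variety $W$, contravariantly, with that of algebraic $\CC$-constructible enhanced ind-sheaves. It is compatible with the six operations. These ind-sheaves live on $W\times\RR$ and are defined by normal forms on sectors, which are preserved by multiplication by $c>0$ on $\RR$. We obtain an exact autoequivalence $\Sc_c$ of holonomic modules that commutes with the six operations and sends $\mc{O}e^f$ to $\mc{O}e^{cf}$. On a connection, it keeps the local system and the splittings, and multiplies the exponents by $c$. It preserves rigidity.

We write $\widehat{P}$ for the Fourier transform, with kernel $\mc{O}e^{-\tau t}$, of a holonomic module $P$ on $U\times\A^1_t$. The following description is due to Malgrange \cite{malgrange} when $U$ is a point. With parameters it follows, as in \cite{DHMS}, from the compatibility of \cite{DK} with direct images.

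\begin{prop}\label{fourier}
Let $Z\subset U\times\A^1$ be finite \'etale over $U$, given locally by the graphs of functions $h_j$. Let $P$ be regular holonomic, with de Rham complex $\mc{F}[d+1]$ locally constant on $Z$ and on its complement. Then $\widehat{P}$ is a connection on $U\times\Gm$, whose space of horizontal sections at $(x,\tau)$ is
\[
\VV_{x,\tau}=H^1_{\{\re(\tau t)\ge-R\}}(\A^1,\mc{F}_x),\qquad R\gg0.
\]
Let $\zeta$ be a direction with $\re(\tau\zeta)>0$ that is parallel to no $h_i(x)-h_j(x)$. Then $\VV_{x,\tau}=\bigoplus\Phi_j$, where $\Phi_j$ is the cohomology with support in the ray $h_j(x)+\RR_{\ge0}\zeta$. On a sector of an arc where these conditions on $\zeta$ hold uniformly, this decomposition gives a splitting, with exponents the polar parts of the $-\tau h_j$.
\end{prop}

\begin{prop}\label{regularmodel}
There are a smooth curve $S$, a non-constant map $\tau\colon S\to\Gm$, a flat $H$-bundle $\mc{P}_S$ on $X\times S$ with associated connection $\mc{M}$, and a semisimple connection $\mc{N}$ on $X\times\Gm$, with the following properties.
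\begin{enumerate}
\item For all real $c$ near $1$ there is a point $s_c\in\tau^{-1}(c)$ at which the fibre of $\mc{P}_S$ is $\Sc_c\mc{P}$.
\item $\mc{M}$ is a summand of $\tau^*\mc{N}$, and over a dense open subset of $\Gm$, $\mc{N}$ is a summand of $\tau_*\mc{M}$.
\item The general fibre of $\mc{N}$ has the same set of formal eigenvalues as $M$.
\item For every $a\in\QQ$, the middle extension of $\mc{N}\otimes\tau^a$ to $X\times\A^1$ is the Fourier transform of a semisimple regular holonomic module.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The family.} Let $k_0\subset\CC$ be a countable algebraically closed field of definition for $\ol{X}$, $D$, $H$ and $\mc{P}$. Choose $c_0>0$ transcendental over $k_0$. Spread $\Sc_{c_0}\mc{P}$ out to a family of flat bundles over a smooth $k_0$-variety $T$. It is then the fibre at a generic point $t_0\in T(\CC)$, and there is a function $\tau$ on $T$ with $\tau(t_0)=c_0$.

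Let $\partial$ be a $k_0$-derivation of $\CC$. Base change by $\exp(\ve\partial)\colon\CC\to\CC[[\ve]]$ gives a deformation of $\Sc_{c_0}\mc{P}$. Along an arc defined over $k_0$, its formal completion is $\bigoplus\mc{O}e^{c(\ve)\mf{a}}\otimes M_{\mf{a}}$, where $\mf{a}$ and $M_{\mf{a}}$ are defined over $k_0$ and $c(0)=c_0$. The function $\exp((c(\ve)-c_0)\mf{a})$ is meromorphic modulo each $\ve^n$, so the deformation is admissible. It is therefore trivial, and the Kodaira--Spencer class of the family vanishes at $t_0$. After shrinking $T$, the connection extends in the directions of $T$. The extension is integrable because $\fh^H=0$.

The exponents along $D_i\times T$ are the $\tau\mf{a}$, since this holds at the generic point $t_0$. By Sibuya's theorem, parallel transport between fibres near $t_0$ preserves splittings along general transversal arcs. So when $\tau(t')=c\tau(t)$ with $c>0$, it identifies the fibre at $t'$ with $\Sc_c$ of the fibre at $t$. For the same reason, the formal monodromy is constant on a Zariski neighbourhood of $t_0$. Restrict to a curve $S$ through $t_0$ on which $\tau$ is \'etale. Applying $\Sc_{c_0}^{-1}$ and dividing $\tau$ by $c_0$, we obtain (1).

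\emph{Homogeneity.} Let $\Omega\supset\CC(S)$ be an algebraic closure of $\CC(\tau)$. We work in the direct limit of the categories of connections on $X\times S'$, for $\CC(S')\subset\Omega$. Fix $c\neq1$ near $1$. The local lift to $S$ of multiplication by $c$ extends to an automorphism $[c]$ of $\Omega$. The bundles $\Sc_c\mc{P}_S$ and $[c]^*\mc{P}_S$ have isomorphic fibres at infinitely many points. Fibrewise isomorphisms are parametrized, generically on the base, by a scheme of finite type, so there is one over $\Omega$. Its logarithmic derivative in $\tau$ is a fibrewise horizontal section of $\fh$, hence zero. Thus $\Sc_c\mc{P}_S\cong[c]^*\mc{P}_S$.

\emph{Descent.} Decompose $\CC^r$ into irreducible $H$-modules, and let $\mc{A}$ be one of the corresponding summands of $\mc{M}$. It is simple over $\Omega$, and $\Sc_c\mc{A}\cong[c]^*\mc{A}$. Let $\Gamma_0\subset\Gal(\Omega/\CC(\tau))$ be the stabilizer of its isomorphism class. Since $\Sc_c$ commutes with the Galois action, $[c]$ normalizes $\Gamma_0$. The branch locus of the corresponding cover is therefore stable under multiplication by $c$. So it lies in $\{0,\infty\}$, and the cover is a Kummer cover $S_0=\Gm\to\Gm$.

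By Tsen's theorem, $H^2(\Gamma_0,\CC^\times)=0$. Hence $\mc{A}$ descends to a connection $\mc{A}_0$ over a dense open subset of $S_0$, and $\Sc_c\mc{A}_0\cong[c]^*\mc{A}_0\otimes\chi$ for a character $\chi$ of finite order. Consider the points of $S_0$ across which no finite order twist of $\mc{A}_0$ extends. They form a finite $[c]$-stable set, so there are none. After a twist, $\mc{A}_0$ is thus a connection on $X\times S_0$. Then $\chi$ is a Kummer character, and replacing $c$ by a power makes it trivial.

Let $\mc{N}$ be the sum of the direct images of the $\mc{A}_0$ to $X\times\Gm$. After replacing $S$ by a finite cover we have (2), and (3) follows from (2).

\emph{Regularity.} For some $c\ne1$ we now have $\Sc_c\mc{N}\cong[c]^*\mc{N}$, and the same holds for $\mc{N}\otimes\tau^a$. Let $P$ be the inverse Fourier transform of the middle extension; it is semisimple. Since $\Sc_c\mc{O}e^{\tau t}=[c]^*\mc{O}e^{\tau t}$, we get $\Sc_cP\cong P$. On any curve, the exponents of the pullback of $P$ then form a finite set stable under multiplication by $c$. So they vanish, and $P$ is regular.
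\end{proof}

\subsection{The auxiliary local system}

Let $P$ be the regular module attached to $\mc{N}$. Choose a dense affine open $U\subset X$ over which $P$ is as in Proposition \ref{fourier}, and let $j\colon Y\to U\times\A^1$ be the complement of $Z$. For each component of $\ol{X}\setminus U$, choose a general transversal arc $x(z)$, ramified so that the $h_j(x(z))$ are Laurent series. For each polar part $\mf{a}$ of these series, let $\Delta_{\mf{a}}$ be the disc $|t-\mf{a}(z)|\le R$, where $R$ is large and $z$ is small in terms of $R$.

For a closed disc $\Delta$, let $t_\tau\in\partial\Delta$ be the point minimizing $\re(\tau t)$. The relative cohomology $H^1(\Delta,t_\tau;\mc{F}_x)$ is the sum of the $\Phi_j$ with $h_j(x)\in\Delta$. It equals $\VV$ for a very large disc, and $\Phi_j$ for a small disc about $h_j$. For $\Delta=\Delta_{\mf{a}}$, it is the graded piece $\gr_{-\tau\mf{a}}$ of $\mc{N}$ along the arc, because in a general direction of $z$ the Stokes filtration is the filtration by supports in half-planes.

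Twisting $\mc{N}$ by $\tau^a$ multiplies the monodromy in $\tau$ on all these spaces by the same root of unity. We replace $\mc{N}$ by a twist for which none of these monodromies has the eigenvalue $1$, enlarge $S$ accordingly, and choose $U$ afterwards. This is not circular: along a divisor inside $X$ the only graded piece is $\VV$. In the exact sequence
\[
0\to H^0(\Delta,\mc{F}_x)\to\mc{F}_{x,t_\tau}\to H^1(\Delta,t_\tau;\mc{F}_x)\to H^1(\Delta,\mc{F}_x)\to0,
\]
the outer terms are constant in $\tau$. So the last term vanishes, and the third is the image of $\gamma_t-1$, where $\gamma_t$ is the monodromy around $\partial\Delta$. This image is a complement to the invariants of $\gamma_t$. In particular, $P$ has no constituent supported on $Z$. Thus $\mc{F}=j_*\LL$ for a semisimple local system $\LL$ on $Y$. The local system $\LL$ records both the formal type and the tensor invariants of $\mc{N}$, as follows.

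First, the formal monodromy on $\gr_{-\tau\mf{a}}$ is the action of $\gamma_z$ on $(\gamma_t-1)\LL$. Here $\gamma_z$ and $\gamma_t$ are the standard loops on the torus
\begin{equation}\label{torus}
|z|=\mathrm{const},\qquad|t-\mf{a}(z)|=R.
\end{equation}
As $z\to0$ and then $R\to\infty$, this torus shrinks to a point of any given good compactification $\ol{Y}$.

Second, let $\Pi_k\subset U\times\A^k$ be the hyperplane $\sum t_i=0$. The module $\widehat{P}$ is the extension by zero of $\mc{N}$, and the Fourier transform turns convolution into tensor product. By Verdier duality,
\begin{equation}\label{invariants}
\Hom(\mc{N}^{\otimes k},\mc{O})=H^{2d+k}_c(\Pi_k,\mc{F}^{\boxtimes k})^\vee.
\end{equation}
Both descriptions remain valid for flat deformations of $\mc{F}$ over $\CC[\ve]/\ve^n$.

Let $\wt{H}$ be the differential Galois group of $\mc{N}$. By Proposition \ref{regularmodel}(2), a subgroup of finite index in $\wt{H}$ maps onto $H$, and over a dense open set $\wt{\fh}$ is a direct summand of $\tau_*\fh$. In particular, $\wt{\fh}$ has no invariants, so $\det\wt{H}$ is finite. Fix $N$ as in Lemma \ref{structuregroup}(1) for $\wt{H}$.

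\begin{lem}\label{Lrigid}
Let $\LL_\ve$ be a deformation of $\LL$ over $\CC[[\ve]]$. Suppose that
\begin{itemize}
\item[(a)] for the local monodromies $\gamma$ around $Z$, the rank of $\gamma-1$ is the same on the generic and special fibres;
\item[(b)] the groups $H^i_c(\Pi_k,(j_*\LL_\ve)^{\boxtimes k})$ are free for $k\le N$;
\item[(c)] on each torus \eqref{torus}, the action of $\gamma_z$ on $(\gamma_t-1)\LL_\ve$ is conjugate to a constant matrix.
\end{itemize}
Then $\LL_\ve$ is trivial.
\end{lem}
\begin{proof}
By (a), $j_*\LL_\ve$ is a flat deformation of $\mc{F}$. Its Fourier transform is a deformation $\mc{N}_\ve$ of $\mc{N}$ on $U\times\Gm$, and it suffices to show that this is trivial. By (b), \eqref{invariants} and Lemma \ref{structuregroup}(1), it is a deformation of flat $\wt{H}$-bundles. It therefore induces a deformation of $\mc{P}_S$ on $U\times S$.

Restrict the latter to the fibre at $s_c$. By (c) and Lemma \ref{structuregroup}(2), it is formally trivial along general arcs transversal to $\ol{X}\setminus U$. In particular, it is regular with trivial monodromy along $X\setminus U$, so it extends to $X$. It is thus an admissible deformation of the rigid bundle $\Sc_c\mc{E}$, and so it is trivial.

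Suppose that $\mc{N}_\ve$ has been trivialized modulo $\ve^n$, and let $\xi\in H^1_{\mathrm{dR}}(U\times\Gm,\wt{\fh})$ be its class at the next order. The image of $\xi$ in $H^1_{\mathrm{dR}}(U\times S,\fh)$ vanishes on infinitely many fibres, and $\fh$ has no horizontal sections on those fibres. By generic base change and the Leray spectral sequence, this image vanishes over a dense open subset of $S$. Since $\wt{\fh}$ is a summand of $\tau_*\fh$, the class $\xi$ vanishes on a dense open set. Hence $\xi=0$.
\end{proof}

\begin{lem}\label{units}
Every eigenvalue of a local monodromy of $\LL$ along $\ol{Y}\setminus Y$ has a power in the group generated by the formal eigenvalues of $\mc{E}$.
\end{lem}
\begin{proof}
Let $b$ be the list of these eigenvalues. Let $e$ be the list of eigenvalues of the $\gamma_z$ on the spaces $(\gamma_t-1)\LL$. By Proposition \ref{regularmodel}(3), the entries of $e$ are powers of formal eigenvalues of $\mc{E}$. Suppose that the group $\langle b,e\rangle$ has larger rank than $\langle e\rangle$.

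Embed a finitely generated ring of definition for $b$, $e$ and the irreducible summands of $\LL$ in the integers of an $\ell$-adic field, and identify $\ol{\QQ}_\ell$ with $\CC$ compatibly. Then $\LL$ becomes an \'etale local system. Let $k_1$ be a finitely generated field of definition for all the geometric data. For $\sigma\in\Gal(\ol{k}_1/k_1)$, the local monodromy of the conjugate $\LL^\sigma$ is that of $\LL$ raised to the power $\chi(\sigma)$, where $\chi$ is the cyclotomic character or its inverse. The point $(\LL^\sigma,e^{\chi(\sigma)})$ depends $\ell$-adically continuously on $\sigma$. We regard it as a point of the product of a torus and the character varieties of the summands.

Let $W$ be the Zariski closure of these points, for $\sigma$ in an open subgroup chosen to make $W$ minimal. By continuity and minimality, every component of $W$ passes through $(\LL,e)$. The character $\chi$ has open image, so $\dim W$ is at least the rank of $\langle b,e\rangle$. The image of $W$ in the torus has dimension at most the rank of $\langle e\rangle$. Hence $W$ contains a curve through $(\LL,e)$ on which $e$ is constant. A formal branch of this curve gives a non-trivial deformation $\LL_\ve$.

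Galois conjugation preserves the ranks in Lemma \ref{Lrigid}(a), the dimensions of the groups $H^i_c(\Pi_k,\mc{F}^{\boxtimes k})$, and the ranks of the operators $(\gamma_z-e_i)^n(\gamma_t-1)$. These numbers are semicontinuous, and on a dense subset of $W$ they take the same values as at $(\LL,e)$. So they are constant near that point. Thus $\LL_\ve$ satisfies (a), (b) and (c), contradicting Lemma \ref{Lrigid}.
\end{proof}

\section{Deduction of the main theorems}\label{deduction}

\subsection{Jump loci}

\begin{proof}[Proof of Theorem \ref{jumpthm}]
The set $Z$ is constructible and defined over $\ol{\QQ}$. Let $Z_0$ be an irreducible component of its closure. Choose a finite subset of $\pi_1(X)$ such that the coefficients of the characteristic polynomials of its elements generate those of all elements over $\ZZ$. These coefficients define a finite map from the $G$-character variety to an affine space \cite{vinberg}. Let $W$ be the image of $Z_0$.

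Take a $\ol{\QQ}$-point $\rho\in Z\cap Z_0$ lying on no other component, and fix a $p$-adic place. Let $V$ be the associated local system of rank $r$, and let $H$ be the Zariski closure of its monodromy. Every irreducible representation of $G$ occurs in a tensor power of $\CC^r$. We apply Theorem \ref{bendthm} with test data that compute the cohomology of enough tensor powers of $V$, on $X$ and on the varieties $X'$. By \eqref{constancy}, all this cohomology is free over $\KK[y^{\pm1}]$.

By Lemma \ref{structuregroup}(1), the completion of $V_y$ at $y=1$ comes from a deformation of $\rho$ with values in $H$. Its local monodromies stay in the $\mc{K}_i$, by Theorem \ref{bendthm}(1) and Lemma \ref{structuregroup}(2). Its generic fibre satisfies the cohomological conditions. It is also completely reducible, since $H$-irreducibility is an open condition. So the generic fibre lies in $Z_0$, and the whole family $V_y$ maps to $W$.

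By Theorem \ref{bendthm}(3), for every $\eta>0$ the variety $W$ has a point, over a valued extension of $\QQ_p$, whose coordinates have absolute value at most $e^\eta$. By quantifier elimination for algebraically closed valued fields, the set of $\eta\geq0$ for which such a point exists does not depend on the field. It is closed, since tropicalizations are closed. Hence $W$ has a $\ol{\ZZ}_p$-point.

This holds at every finite place. Rumely's theorem \cite{rumely,MB} states that an irreducible affine variety over $\ol{\QQ}$ with integral points at all finite places has a Zariski dense set of $\ol{\ZZ}$-points. The preimages of these points are dense in $Z_0$, and Proposition \ref{Gintegral} applies to them.
\end{proof}

\subsection{Rigid flat bundles}

We return to the notation of \S\ref{reduction}.

\begin{prop}\label{Lintegral}
The traces of $\LL$ are integral over $\Lambda$.
\end{prop}
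\begin{proof}
Embed a finitely generated field of definition of $\LL$, containing $\Lambda$, in a $p$-adic field $K$ in such a way that $|\Lambda|\le1$. By Lemma \ref{valuative}, it suffices to bound the trace of each $\gamma\in\pi_1(Y)$ by $1$. Lemma \ref{units} shows that Theorem \ref{bendthm} applies to $\LL$. We check that, for suitable test data, the completion of $\LL_y$ at $y=1$ satisfies the hypotheses of Lemma \ref{Lrigid}. To apply that lemma, we embed $\KK$ in $\CC$ over the field of definition.

Conditions (a) and (c) follow from Theorem \ref{bendthm}(1), since each torus \eqref{torus} lies near a point of $\ol{Y}$.

For (b), stratify $\Pi_k$ by the set $I$ of indices $i$ with $(x,t_i)\in Z$, and call the strata $E_I$. The stratum $E_\emptyset$ is smooth and maps to $Y^k$, so it defines a test datum. Let $j'\colon Y'\to U\times\A^k$ be the open set where no $(x,t_i)$ lies in $Z$. Near $Z$, the local system $\LL$ is the sum of a part with trivial local monodromy and a part without the eigenvalue $1$. Hence, on $E_I$, the sheaf $\mc{F}^{\boxtimes k}$ is a direct summand of $Rj'_*\LL^{\boxtimes k}$, compatibly with the grading. For $I\ne\emptyset$, choose a good compactification of $Y'$ that dominates a compactification of $U\times\A^k$, maps to $\ol{Y}^k$, and in which the preimage of $E_I$ is a union of strata. This gives the remaining test data. By Theorem \ref{bendthm}(2) and proper base change, $(\mc{F}^{\boxtimes k})_{\alpha_0}$ has no compactly supported cohomology on any $E_I$, and therefore none on $\Pi_k$. Now \eqref{constancy} gives (b).

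The trace of $\gamma$ on $\LL_y$ is thus a Laurent polynomial that is constant to all orders at $y=1$, so it is constant. By Theorem \ref{bendthm}(3), its absolute value is at most $e^\eta$. As $\eta$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(1) By Proposition \ref{Lintegral}, $\LL$ is defined over a finite extension of the fraction field of $\Lambda$. Let $A$ be the integral closure of $\Lambda$ in it. Non-degeneracy of the trace form gives a local system $\LL_A\subset\LL$ of finitely generated $A$-modules with $\LL_A\otimes_A\CC=\LL$. Apply the formulas of Proposition \ref{fourier} to $j_*\LL_A$, at $\tau=1$. We obtain a local system $\VV_A$ of finitely generated $A$-modules on $U$ with $\VV_A\otimes_A\CC=\VV$, and all the decompositions $\bigoplus\Phi_j$ are defined over $A$. The connection $M$ is a summand of the fibre of $\mc{N}$ at $\tau=1$, so (1) follows.

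(2) If $\mc{E}$ is integral, then its formal monodromies preserve a lattice, so their eigenvalues are units. Conversely, suppose that the formal eigenvalues are units, so that $A$ is a ring of integers.

For each pair $(x,\zeta)$ as in Proposition \ref{fourier}, let $\TT$ be the torus whose character group is generated by the germs $h_j$ at $x$. Let it act on $\Phi_j$ through $h_j$. We claim that $\TT\subset\wt{H}$. A horizontal tensor of $\mc{N}$ has moderate growth in $\tau$. Its component of weight $h\neq0$ grows like $e^{-\tau h}$ on a sector of opening greater than $\pi$, because $\zeta$ can be varied slightly. So that component vanishes. Thus $\TT$ fixes all horizontal tensors, and the claim follows as $\wt{H}$ is reductive. Being connected, $\TT$ preserves $M$ and acts on it through $H$.

The pairs $(x,\zeta)$ form a semialgebraic set, which has finitely many connected components. So up to conjugation by monodromy, we obtain finitely many tori $\TT_\nu\to H$. By Proposition \ref{fourier}, every arc in $U$ is covered by sectors carrying splittings that factor through these tori.

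Choose $t_\nu\in\TT_\nu$ of order $q_1q_2$, for distinct large primes $q_1$ and $q_2$, such that the ratio of any two distinct weights of $\VV$ takes a value of order $q_1q_2$ on $t_\nu$. The differences of the distinct eigenvalues of $t_\nu$ are then units. So the weight projectors are polynomials in $t_\nu$ with coefficients in $\ol{\ZZ}$. Let $\Gamma\subset H$ be generated by the monodromy and the images of the $t_\nu$. Its eigenvalues are algebraic integers, because its generators preserve $\VV_A\otimes_A\ol{\ZZ}$. A $\Gamma$-stable subspace of $\CC^r$ is a local subsystem compatible with the splittings. It therefore comes from a subconnection and is $H$-stable. Hence $\Gamma$ acts semisimply.

By Proposition \ref{Gintegral} we may conjugate $\Gamma$ into some $G(\cO_F)$. After enlarging $F$, the weight projectors are matrices over $\cO_F$. So each $\TT_\nu\to\SL_r$ is defined over $\cO_F$, and by flatness it factors through $G$. Thus $\mc{E}$ is integral.

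(3) Let $Q$ be the quotient of $H^0$ by the subgroup in the statement; it is a torus. The flat bundle for the corresponding quotient of $H$ is regular and quasi-unipotent, so its local monodromies have finite order. Let $X'\to X$ be the \'etale cover with group $\pi_0=H/H^0$, and let $\ol{X}{}'$ be a good compactification. Some power of the Zariski dense homomorphism $\pi_1(X')\to Q$ is then a point of the algebraic group
\[
\Hom_{\pi_0}\bigl(H_1(\ol{X}{}',\ZZ),Q\bigr).
\]
The Lie algebra of $Q$ is a summand of the centre $\mf{z}$ of $\fh$. So the Lie algebra of the displayed group consists of classes in $H^1(X,\mf{z})$ that are trivial on transversal arcs. As $\mf{z}$ is abelian, such a class exponentiates to an admissible deformation of $\mc{E}$, and so it is zero. The displayed group is therefore finite, and $Q$ is trivial.
\end{proof}

\begin{thebibliography}{DHMS20}

\bibitem[BDDM22]{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng and C.~Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.

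\bibitem[BHKT19]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare and J.~Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

\bibitem[CL25]{CL} S.~Coccia and D.~Litt, \emph{Density of integral points in the Betti moduli of quasi-projective varieties}, arXiv:2507.00167.

\bibitem[CS08]{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[DHMS20]{DHMS} A.~D'Agnolo, M.~Hien, G.~Morando and C.~Sabbah, \emph{Topological computation of some Stokes phenomena on the affine line}, Ann. Inst. Fourier 70 (2020).

\bibitem[dJE24]{dJE} J.~de Jong and H.~Esnault, \emph{Integrality of the Betti moduli space}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[dJEG22]{dJEG} J.~de Jong, H.~Esnault and M.~Groechenig, \emph{Rigid non-cohomologically rigid local systems}, preprint, 2022.

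\bibitem[DK16]{DK} A.~D'Agnolo and M.~Kashiwara, \emph{Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES 123 (2016).

\bibitem[DM24]{DM} Y.~Deng and C.~Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, preprint, 2024.

\bibitem[Dri18]{drinfeld} V.~Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).

\bibitem[EG18]{EG} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

\bibitem[EK23]{EK} H.~Esnault and M.~Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. 257 (2023).

\bibitem[GMN13]{GMN} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[GS92]{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

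\bibitem[Ito20]{ito} Y.~Ito, \emph{Note on the algebraic irregular Riemann--Hilbert correspondence}, arXiv:2004.13518.

\bibitem[JZ00]{JZ} J.~Jost and K.~Zuo, \emph{Harmonic maps into Bruhat--Tits buildings and factorizations of $p$-adically unbounded representations of $\pi_1$ of algebraic varieties, I}, J. Algebraic Geom. 9 (2000).

\bibitem[KNPS15]{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

\bibitem[KP20]{KP} C.~Klevdal and S.~Patrikis, \emph{$G$-rigid local systems are integral}, arXiv preprint, September 2020.

\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Mal91]{malgrange} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Birkh\"auser, 1991.

\bibitem[MB89]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I, II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

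\bibitem[Moc11]{mochizuki} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem[Ope26]{OAI} OpenAI, \emph{Integral points on character varieties of curves}, preprint, 2026, github.com/openai/math.

\bibitem[Rum86]{rumely} R.~Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. 368 (1986).

\bibitem[Sab13]{sabbah:stokes} C.~Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. 2060, Springer, 2013.

\bibitem[Sab22]{sabbah:rigid} C.~Sabbah, \emph{Remarks on rigid irreducible meromorphic connections on the projective line}, arXiv:2212.07746.

\bibitem[Sim92]{simpson} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[SV19]{SV} J.~Solomon and M.~Verbitsky, \emph{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. 155 (2019).

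\bibitem[Vin96]{vinberg} E.~Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996).

\end{thebibliography}
\end{document}
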